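# Gradient regularity for the subelliptic $p$-Laplacian in every step

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that weak solutions of $p$-Laplace type equations built on Hörmander vector fields of arbitrary step have Hölder continuous horizontal gradient, for every $1<p<\infty$. The same holds for locally bounded solutions of the parabolic equation. The elliptic result was known in step two and was open for general Carnot groups. The parabolic result is new already in the Heisenberg group. The proof treats a central variable of a Carnot group as a time variable and proceeds by induction on the dimension of the group.

## 1. Introduction

Let $X=(X_1,\dots,X_m)$, $m\ge2$, be smooth vector fields on an open set $\Omega\subset\mathbb R^n$. Assume that their commutators of length at most $s$ span $\mathbb R^n$ at every point. Define $X^*$ by $\langle X^*\sigma,\phi\rangle=\int\sigma\cdot X\phi$. The model equations are
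$$X^*(|Xu|^{p-2}Xu)=0,\qquad \partial_tu+X^*(|Xu|^{p-2}Xu)=0 .$$

Fix $1<p<\infty$ and $L\ge1$, and put $p'=p/(p-1)$. Let $\mathcal A$ be the class of continuous maps $A:\mathbb R^m\to\mathbb R^m$ that are $C^1$ off the origin, vanish at the origin, and satisfy
$$DA(\xi)\zeta\cdot\zeta\ge L^{-1}(\mu+|\xi|)^{p-2}|\zeta|^2,\qquad |DA(\xi)|\le L(\mu+|\xi|)^{p-2}\tag{1.1}$$
for some $\mu\in[0,1]$. We do not assume that $DA$ is symmetric. For a field $A(x,\xi)$ we require $A(x,\cdot)\in\mathcal A$ with a fixed $\mu$, and
$$|A(x,\xi)-A(x',\xi)|\le L|x-x'|^{\gamma_0}(1+|\xi|)^{p-1}\tag{1.2}$$
for some $\gamma_0\in(0,1]$.

A *solution* always means a distributional solution with $u,Xu\in L^p_{\rm loc}$. Hölder norms are Euclidean. Using the Carnot–Carathéodory distance would only change the exponents.

### Previous results

In $\mathbb R^n$, Hölder continuity of the gradient is classical [DB1, To, DB2].

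In the Heisenberg group, the elliptic problem was solved by Zhong [Zh] and Mukherjee–Zhong [MZ]. Their results were extended to right-hand sides [MS], contact manifolds [CCLO] and compact semisimple groups [DM1]. To our knowledge, the most general result for all $p$ is that of Citti and Mukherjee [CM], which covers Hörmander vector fields of **step two**.

In higher step only partial results were available:

- Capogna [Ca] treated quadratic growth, $p=2$, in Carnot groups.
- Domokos [Do2] treated $p$ close to $2$.
- Domokos and Manfredi treated the nondegenerate case $\mu>0$, for $2\le p<\min\{\frac{2s}{s-1},\frac{2Q+8}{Q-2}\}$ with $Q$ the homogeneous dimension [DM2], and in special groups such as the Engel group [DM3].

For the parabolic equation in the Heisenberg group, Capogna, Citti and Garofalo [CCG] proved smoothness when $\mu>0$ and $p\ge2$. For $\mu=0$, Capogna, Citti and Zhong [CCZ1] proved that $Xu$ is locally bounded when $2\le p\le4$. They conjectured the same for bounded solutions and all $p>1$.

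The survey [CCZ2] lists as Problem (i) the $C^{1,\alpha}$ regularity in general Carnot groups, which it calls "completely open". Its Problem (iv) asks for the parabolic theory for all $1<p<\infty$, in the Heisenberg group or in general Carnot groups.

### New results

We solve both problems, for arbitrary Hörmander vector fields.

**Theorem 1.** *Let $G$ be a Carnot group of any step, with horizontal frame $X$ and Carnot–Carathéodory balls $B_r$ centred at the identity. There are $\alpha\in(0,1)$ and $C$, depending only on $G,p,L$, such that for every $A\in\mathcal A$ and every solution $u\in L^p(B_1)$ of $X^*A(Xu)=0$ in $B_1$,*
$$\|Xu\|_{C^\alpha(B_{1/2})}\le C\big(1+\|u\|_{L^p(B_1)}\big).$$

Let $Q_{m,s}$ be the homogeneous dimension of the free Carnot group of step $s$ on $m$ generators.

**Theorem 2.** *Let $X$ be Hörmander vector fields of any step $s$, and assume (1.1) and (1.2). Let $f\in L^{q_0}_{\rm loc}(\Omega)$, where $q_0>Q_{m,s}$ and $q_0\ge p'$. Then every solution of*
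$$X^*A(x,Xu)=f\tag{1.3}$$
*has $Xu\in C^\alpha_{\rm loc}(\Omega)$, with $\alpha=\alpha(m,s,p,L,\gamma_0,q_0)>0$.*

**Theorem 3.** *Under the same assumptions on $X$ and $A$, every locally bounded solution of*
$$\partial_tu+X^*A(x,Xu)=0\tag{1.4}$$
*in $\Omega\times(0,T)$ has $Xu\in C^\alpha_{\rm loc}(\Omega\times(0,T))$, with $\alpha=\alpha(m,s,p,L,\gamma_0)>0$. If $p\ge2$, then also $\partial_tu\in L^q_{\rm loc}$ for all $q<\infty$.*

For $p$ near $1$, boundedness cannot be dropped from Theorem 3 even in $\mathbb R^n$ [DB2].

### The idea

The starting point is the regularization argument of Schimperna and Segatti [SS, §4] for the equation $\alpha(u_t)-\Delta u+W'(u)=f$. They run a Moser-type iteration on $u_t$, the derivative along a symmetry of the equation. Each step tests *both* the differentiated equation and the undifferentiated equation with powers of $u_t$. Once $u_t$ is controlled, they read the equation as a family of problems in one variable fewer.

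We apply this scheme to the increments $w$ of $u$ along the centre of a Carnot group, and to increments in time. Testing the undifferentiated equation with $u|w|^q$ removes the unknown weight $|Xu|^{p-2}$ from the right side of the Caccioppoli inequality for $w$. Iteration then shows that $u$ is more regular along the centre than Lipschitz scaling requires. At small scales, $u$ is therefore close to a solution on a quotient group, and we can use induction on the dimension. We never differentiate the equation horizontally, so no commutator terms appear.

Several other ingredients have known origins. Fractional differences along the centre were used in [Ca, Do1]. The iteration of second differences with growing exponents follows Brasco, Lindgren and Schikorra [BLS]. The auxiliary function $u^2|w|^q$ is of Bernstein type. Lemma 7 is a quantitative form of the Murat–Tartar div–curl argument combined with monotonicity. Proposition 8 uses a two-stage Campanato argument, as in [Ma]. In $\mathbb R^n$, a reduction of parabolic to elliptic regularity through a bound on $u_t$ was obtained by another method in [LLYZ].

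## 2. Preliminaries

Euclidean mollifications of $u$ converge locally in the norm $\|u\|_p+\|Xu\|_p$ (Friedrichs' lemma; see [GN]). Hence the usual chain and product rules hold.

Let $A\in\mathcal A$ and $N=\mu+|\xi|+|\xi'|$. Integrating (1.1) along a segment gives
$$(A(\xi)-A(\xi'))\cdot(\xi-\xi')\ge cN^{p-2}|\xi-\xi'|^2,\qquad |A(\xi)-A(\xi')|\le CN^{p-2}|\xi-\xi'|.\tag{2.1}$$
Such expressions are read as $0$ when $N=0$. If $\xi,\xi'$ lie in a bounded subset of $L^p$ of a finite measure space, Hölder's inequality gives
$$\begin{aligned}
\|\xi-\xi'\|_p^{\max(p,2)}&\le C\int(A(\xi)-A(\xi'))\cdot(\xi-\xi'),\\
\|A(\xi)-A(\xi')\|_{p'}&\le C\|\xi-\xi'\|_p^{\min(1,p-1)}.
\end{aligned}\tag{2.2}$$
Dividing a solution by $M\ge1$ replaces $A$ by $M^{1-p}A(M\,\cdot)$. This preserves $\mathcal A$ and (1.2).

We identify a Carnot group of step $s$ with a Euclidean space through graded exponential coordinates. We write $\delta_r$ for the dilations, $Q$ for the homogeneous dimension, and $|g|_c$ for the Carnot–Carathéodory distance from $g$ to the identity $0$. Lebesgue measure is bi-invariant, and the left-invariant fields $X_i$ are divergence free. On bounded sets,
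$$|g|\le C|g|_c,\qquad |g^{-1}g'|_c\le C|g-g'|^{1/s}.$$
Integration along a geodesic gives
$$\|F(\cdot\,g)-F\|_{L^p(B_r)}\le |g|_c\,\|XF\|_{L^p(B_{r+|g|_c})}.\tag{2.3}$$
Since $X_1y_1=1$, integration by parts gives the Poincaré inequality $\|\phi\|_p\le C\|X\phi\|_p$ for $\phi\in C_c^\infty(B_1)$.

Besides textbook facts, we use three published results.

**(F1) Local boundedness** (Caccioppoli's inequality and Moser's iteration; see [CDG]). In a Carnot group, solutions of $X^*A(Xu)=0$ in $B_1$, with $A\in\mathcal A$, satisfy
$$\|u\|_{L^\infty(B_{3/4})}+\|Xu\|_{L^p(B_{3/4})}\le C(1+\|u\|_{L^p(B_1)}).$$

**(F2) The Euclidean theorem** ([To, Theorem 1], together with (F1)). Theorem 1 holds for the abelian group $G=\mathbb R^m$.

**(F3) Lifting and approximation** [RS, Theorems 4 and 5]. Let $H$ be the free Carnot group of step $s$ on $m$ generators $X_i^H$. Near any point of $\Omega$ one can add variables $x''$ and form smooth fields $\widetilde X_i=X_i+\sum_l c_{il}\partial_{x''_l}$ on an open set $O\subset\mathbb R^{\dim H}$, with the following property. There is a smooth map $(x,x')\mapsto\Theta_x(x')$ from $O\times O$ to $H$ such that each $\Theta_x$ is a diffeomorphism onto its image, $\Theta_x(x)=0$, and
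$$(\Theta_x)_*\widetilde X_i=X_i^H+\sum_j a_{ij}(x,y)\,\partial_{y_j}.$$
The $a_{ij}$ are smooth. The Taylor series of $a_{ij}(x,\cdot)$ at $0$ contains only monomials whose weighted degree is at least the weight of $y_j$.

## 3. Regularity along a symmetry

Put $d=\max\{2-p,0\}$, so that $0\le d<1$. The first lemma requires no bracket condition, and $A$ need only be measurable in $x$.

**Lemma 4.** *Let $u,\tilde u$ solve (1.4) in an open set $\mathcal O$, with $|u|,|\tilde u|\le1$. Put $w=u-\tilde u$ and $N=\mu+|Xu|+|X\tilde u|$. Let $q\ge2$, $\ell\ge p+2$ and $\eta\in C_c^\infty(\mathcal O;[0,1])$. Define*
$$E=\int N^{p-2}|Xw|^2|w|^{q-2}\eta^\ell,\qquad P=\int N^p|w|^q\eta^\ell,$$
$$R=\int N^{p-1}\big(|Xw||w|^{q-1}\eta^\ell+|w|^q\eta^{\ell-1}\big),\qquad J=\int|w|^{q-d}\eta^{\ell-p}.$$
*Then*
$$E+P+R\le CJ,$$
*where $C$ depends only on $p,L,q,\ell$ and $\sup(|X\eta|+|\partial_t\eta|)$. The same holds for stationary solutions, with integrals over space only.*

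*Proof.* All the integrals are finite, because $N\in L^p_{\rm loc}$, $|Xw|\le N$ and $|w|\le2$. By Hölder's inequality,
$$R\le (EP)^{1/2}+CP^{1/p'}J^{1/p}.\tag{3.1}$$

Put $\sigma=A(x,Xu)$ and $\sigma'=\sigma-A(x,X\tilde u)$. Then $\partial_tu+X^*\sigma=0$ and $\partial_tw+X^*\sigma'=0$. For $\Phi\in C^2(\mathbb R^2)$ we have
$$\int\sigma\cdot X\big(\Phi_u(u,w)\eta^\ell\big)+\int\sigma'\cdot X\big(\Phi_w(u,w)\eta^\ell\big)=\int\Phi(u,w)\,\partial_t\eta^\ell.\tag{3.2}$$
To see this, mollify both equations in time. Test them with $\Phi_u\eta^\ell$ and $\Phi_w\eta^\ell$, evaluated at the mollified pair, and add. One can pass to the limit because $u,w$ are bounded and $Xu,Xw\in L^p_{\rm loc}$. In the stationary case (3.2) holds with right side zero.

Let $T=\int N^{p-2}|Xw||w|^{q-1}\eta^{\ell-1}$.

*First estimate.* Take $\Phi=|w|^q$ in (3.2). By (2.1),
$$E\le C(J+T).\tag{3.3}$$

*Second estimate.* Take $\Phi=\frac12u^2|w|^q$, so that $\Phi_u=u|w|^q$ and $\Phi_w=\frac q2u^2|w|^{q-2}w$. Expand (3.2), using $|\sigma|\le CN^{p-1}$ and $|\sigma'|\le CN^{p-2}|Xw|$. This gives
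$$\int\sigma\cdot Xu\,|w|^q\eta^\ell\le C(J+R+E+T).$$
At each point, either $|Xw|\ge N/2$ or $N\le2\mu+4|Xu|$. Hence
$$N^p\le C\big(1+\sigma\cdot Xu+N^{p-2}|Xw|^2\big).$$
Since $|w|\le2$, it follows that $P\le C(J+R+E+T)$. Using (3.1), Young's inequality and then (3.3), we obtain
$$E+P\le C(J+T).\tag{3.4}$$

*Absorbing $T$.* If $p\ge2$, Hölder's inequality gives
$$T\le E^{1/2}P^{(p-2)/(2p)}J^{1/p}.$$
If $p<2$, then $p'>2$ and $|Xw|\le N$ imply $(N^{p-2}|Xw|)^{p'}\le N^{p-2}|Xw|^2$. Hence
$$T\le E^{1/p'}\Big(\int|w|^{q-2+p}\eta^{\ell-p}\Big)^{1/p}=E^{1/p'}J^{1/p}.$$
In both cases $T\le(E+P)^{1/p'}J^{1/p}$. So (3.4) gives $E+P\le CJ$, and (3.1) gives $R\le CJ$. ∎

**Proposition 5 (the centre).** *Let $G$ be a Carnot group of step $s$. Fix $Z$ in the last layer of its Lie algebra, and put $z_h=\exp(hZ)$. Let $u$ solve $X^*A(Xu)=0$ in $B_1$, with $A\in\mathcal A$ and $|u|\le1$. Suppose that*
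$$0<\beta<1,\qquad \beta\,|p-2|<p/s.\tag{3.5}$$
*Then for every $q<\infty$ there are $C,h_0>0$, independent of $u$ and $A$, such that*
$$\|u(\cdot\,z_h)-u\|_{L^q(B_{1/2})}\le C|h|^\beta\qquad(|h|\le h_0).$$

Since $|p-2|<p$, condition (3.5) allows some $\beta>1/s$ whenever $s\ge2$. Lipschitz continuity for the Carnot–Carathéodory distance would give only $\beta=1/s$.

*Proof.* Put $w_h=u(\cdot\,z_h)-u$. For $a\ge2$ and $\vartheta\ge0$, let $S(a,\vartheta)$ be the statement that for every $r<1$ there are $C,h_0>0$, independent of $u$ and $A$, such that
$$\int_{B_r}|w_h|^a\le C|h|^\vartheta\qquad(|h|\le h_0).$$
We claim that
$$S(a,\vartheta)\ \Longrightarrow\ S(a^+,\vartheta^+),\qquad a^+=a+|p-2|,\quad \vartheta^+=\min\{\vartheta+p/s,\ \beta a^+\}.\tag{3.6}$$

Since $z_h$ is central, $u(\cdot\,z_h)=u(z_h\,\cdot)$ is a solution. We apply Lemma 4 to this function and $u$, with exponent $\bar q=a+d$. Pointwise,
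$$|Xw_h|^p|w_h|^{a^+-p}\le N^{p-2}|Xw_h|^2|w_h|^{\bar q-2}+N^p|w_h|^{\bar q}.$$
For $p\ge2$ this holds because $a^+-p=\bar q-2$ and $|Xw_h|\le N$. For $p<2$ we have $a^+=\bar q$, and the left side is the product of the two terms on the right raised to the powers $p/2$ and $1-p/2$.

Put $F=|w_h|^{a^+/p-1}w_h$, noting that $a^+\ge p$. For $r<r'<r''<1$ and small $h$, Lemma 4 and $S(a,\vartheta)$ give
$$\int_{B_{r'}}|XF|^p\le C\int_{B_{r''}}|w_h|^a\le C|h|^\vartheta .$$
We have $w_h(\cdot\,z_h)-w_h=w_{2h}-2w_h$ and $|z_h|_c\le C|h|^{1/s}$. So by (2.3),
$$\int_{B_r}|w_{2h}-2w_h|^{a^+}\le C\int_{B_r}|F(\cdot\,z_h)-F|^p\le C|h|^{\vartheta+p/s}.$$
Let $b=\vartheta^+/a^+\le\beta<1$. In the norm of $L^{a^+}(B_r)$, we have shown that
$$\|w_h\|\le\tfrac12\|w_{2h}\|+C|h|^b\qquad(|h|\le h_0).$$
Iterate this up to the first $j$ with $2^j|h|>h_0$, and use $|w_{2^jh}|\le2$:
$$\|w_h\|\le C2^{-j}+C|h|^b\sum_{i\ge0}2^{(b-1)i}\le C|h|^b.$$
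This proves (3.6).

The statement $S(\max\{q,2\},0)$ is trivial. Each use of (3.6) lowers $\beta a-\vartheta$ by the fixed amount $p/s-\beta|p-2|>0$, until it reaches zero. After finitely many steps we obtain $S(a,\beta a)$ for some $a\ge q$. ∎

**Proposition 6 (time).** *Let $u$ be a locally bounded solution of (1.4). For every compact set $K$ in its domain and every $q<\infty$,*
$$\|u(\cdot,\cdot+h)-u\|_{L^q(K)}\le C|h|^{1/(1+d)}\qquad\text{for small }|h|.$$
*In particular, $\partial_tu\in L^q_{\rm loc}$ for all $q<\infty$ if $p\ge2$.*

The exponent $1/(1+d)$ exceeds $1/2$ for every $p>1$.

*Proof.* We may assume $|u|\le1$, $q\ge2$ and $h>0$. Take a cutoff $\eta$ equal to $1$ on $K$, and put
$$w_h=u(\cdot,\cdot+h)-u,\qquad \ell=p(q+1),\qquad \Psi(h)=\iint|w_h|^{q+1}\eta^\ell .$$
With $\sigma=A(x,Xu)$, the equation says that $\partial_hw_h=-X^*\sigma(\cdot,\cdot+h)$. Mollifying in time as in (3.2), we get
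$$\Psi(h)=-(q+1)\int_0^h\!\!\iint\sigma(x,t+\tau)\cdot X\big(|w_\tau|^{q-1}w_\tau\,\eta^\ell\big)\,dx\,dt\,d\tau .$$
The inner integral is bounded by $CR$, where $R$ is the quantity in Lemma 4 for the pair $u(\cdot,\cdot+\tau)$, $u$. Therefore
$$\Psi(h)\le C\int_0^h\!\!\iint|w_\tau|^{q-d}\eta^{\ell-p}\,dx\,dt\,d\tau\le C\int_0^h\Psi(\tau)^{\frac{q-d}{q+1}}\,d\tau .$$
The last step is Hölder's inequality, using $\ell-p=pq\ge p(q-d)$.

Thus the finite quantity $\Psi^*(h)=\sup_{\tau\le h}\Psi(\tau)$ satisfies $\Psi^*(h)\le Ch\,\Psi^*(h)^{(q-d)/(q+1)}$. Hence $\Psi(h)^{1/(q+1)}\le Ch^{1/(1+d)}$. ∎

## 4. A perturbation theorem

In this section $H$ is a Carnot group **for which Theorem 1 holds**, with exponent $\alpha$. We write $X,n,s,Q$ for its horizontal frame, dimension, step and homogeneous dimension.

Points of $H\times\mathbb R$ are written $(y,z)$. Fix $\omega\ge1$ and put
$$\mathcal C_r=B_r\times(-r^\omega,r^\omega),\qquad \nu=Q+\omega,\qquad \|F\|_{q,r}=\Big(\frac1{|\mathcal C_r|}\int_{\mathcal C_r}|F|^q\Big)^{1/q}.$$

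Let $Y=(Y_1,\dots,Y_m)$ be smooth vector fields on such a cylinder, and let $\lambda\ge0$. We consider functions with $u,\ \xi:=Yu\in L^p$ and $\sigma,f\in L^{p'}$, where $u$ is bounded if $\lambda>0$. We assume that, in the sense of distributions,
$$\lambda\partial_zu+Y^*\sigma=f,\qquad \tfrac\lambda2\partial_z(u^2)+Y^*(u\sigma)+\sigma\cdot\xi=fu .\tag{4.1}$$

The second identity follows from the first in the two cases we need. If $\lambda=0$, test with $u\phi$. If the $Y_i$ are independent of $z$ and have no $\partial_z$ component, mollify in $z$ and then do the same. The system (4.1) is preserved when a constant is subtracted from $u$.

**Lemma 7.** *There are $\theta>0$ and $C$, depending only on $H,p,L,\omega$, with the following property. Suppose that (4.1) holds in $\mathcal C_1$, with $\|u\|_{p,1}+\|\xi\|_{p,1}\le1$. Let $U(y)=\frac12\int_{-1}^1u(y,z)\,dz$ and $A\in\mathcal A$. Assume that, for some $\varepsilon>0$,*
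$$\|Y-X\|_{C^1(\mathcal C_1)}+\|\sigma-A(\xi)\|_{p',1}+\|f\|_{p',1}+\|u-U\|_{p,1}+\lambda\|u-U\|_{p',1}\le\varepsilon .$$
*Then there are $c\in\mathbb R$ and $b\in\mathbb R^m$, with $|b|\le C$, such that for $0<\rho\le1$,*
$$\|u-c\|_{p,\rho}\le C(\rho+\varepsilon^\theta\rho^{-\nu}),\qquad \|\xi-b\|_{p,\rho}\le C(\rho^\alpha+\varepsilon^\theta\rho^{-\nu}).\tag{4.2}$$

*Proof.* We may assume that $\varepsilon$ is below any fixed threshold, since otherwise $c=0$, $b=0$ work. Call a quantity *small* if it is at most $C\varepsilon^\theta$, for some $C,\theta>0$ depending only on $H,p,L,\omega$. Put
$$\tau=\varepsilon^{1/(Q+s+1)},\qquad h=\tau^{1/(Q+s+1)}.$$
Then $\varepsilon\tau^{-Q-s}=\tau$ and $\varepsilon h^{-s}\le\tau h^{-Q-s}=h$.

**Step 1: translations of $U$.** We show that
$$\|U(g\,\cdot)-U\|_{L^p(B_{1/2})}\le Ch\qquad\text{for }|g|_c\le\tau.\tag{4.3}$$

By the standard proof of Chow's theorem [Kr], there are indices $i_1,\dots,i_n$ and a closed Euclidean ball $\mathcal T\subset\{t\in\mathbb R^n:\sum|t_j|<1/8\}$ such that
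$$F(t)=\exp(t_1X_{i_1})\cdots\exp(t_nX_{i_n})$$
is a diffeomorphism on a neighbourhood of $\mathcal T$. Note that $F(ht)=\delta_hF(t)$. Fix a smooth probability density $\chi$ supported in the interior of $\mathcal T$. Its push-forward under $F$ has a density $k\in C_c^\infty(B_{1/8})$.

Let $\Phi_t$ be the map that flows successively along $Y_{i_1},\dots,Y_{i_n}$ for times $t_1,\dots,t_n$. Put $D=B_{3/4}\times(-\frac12,\frac12)$ and $\pi(y,z)=y$. For $t\in\mathcal T$, the trajectories defining $\Phi_{ht}$ on $D$ stay in a compact subset of $\mathcal C_1$. The flows have Jacobians bounded above and below.

Integrating $Yu$ along these trajectories gives $\|u\circ\Phi_{ht}-u\|_{L^p(D)}\le Ch$. Since $\|u-U\|_{p,1}\le\varepsilon\le h$, we obtain
$$\|U\circ\pi\circ\Phi_{ht}-U\|_{L^p(D)}\le Ch .\tag{4.4}$$

By Gronwall's lemma, $\pi\Phi_{ht}(y,z)-yF(ht)$ and its first derivatives in $t$ are $O(\varepsilon)$. Hence the map
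$$F_{y,z}(t)=\delta_{1/h}\big(y^{-1}\pi\Phi_{ht}(y,z)\big)$$
satisfies $\|F_{y,z}-F\|_{C^1(\mathcal T)}\le C\varepsilon h^{-s}\le Ch$. It is therefore an embedding of $\mathcal T$ into $B_{1/8}$ whose image contains $\operatorname{supp}k$. The push-forward of $\chi$ under $F_{y,z}$ has a density $k_{y,z}$, and
$$k_{y,z}(F_{y,z}(t))=\frac{\chi(t)}{|\det DF_{y,z}(t)|}=k(F(t))+O(h)=k(F_{y,z}(t))+O(h).$$
So $|k_{y,z}-k|\le Ch\,\mathbf 1_{B_{1/8}}$.

Average (4.4) against $\chi(t)\,dt$, and replace $k_{y,z}$ by $k$. This gives
$$\|U-W\|_{L^p(B_{3/4})}\le Ch,\qquad W(y):=\int U(y\,\delta_hg)\,k(g)\,dg .$$
Since $W(y)=h^{-Q}\int U(y')\,k(\delta_{1/h}(y^{-1}y'))\,dy'$, the Euclidean Lipschitz constant of $W$ is at most $Ch^{-Q-s}$. Also $|gy-y|\le C\tau$ when $|g|_c\le\tau$. As $\tau h^{-Q-s}=h$, estimate (4.3) follows.

**Step 2: averaging.** Fix a probability density $\psi\in C_c^\infty(-1,1)$ that is positive on $[-\frac12,\frac12]$. Define functions of $y$ by
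$$\bar\xi=\int\xi\,\psi\,dz,\qquad a=\int A(\xi)\,\psi\,dz,\qquad e=\int A(\xi)\cdot\xi\,\psi\,dz .$$

Test $\xi=Yu$ and the two identities (4.1) with $\phi(y)\psi(z)$, where $\phi\in C_c^\infty(B_1)$. Since $\int\psi'=0$, the terms containing $\lambda$ equal, up to sign,
$$\lambda\int(u-U)\phi\psi'\qquad\text{and}\qquad\frac\lambda2\int(u-U)(u+U)\phi\psi'.$$
Both are $O(\varepsilon\|\phi\|_\infty)$. In the other terms we replace $Y,\sigma,u,f$ by $X,A(\xi),U,0$, at a cost $O(\varepsilon\|\phi\|_{C^1})$. Thus each of the distributions
$$XU-\bar\xi,\qquad X^*a,\qquad X^*(Ua)+e$$
is bounded by $C\varepsilon\|\phi\|_{C^1}$ when applied to $\phi$.

Let $k_\tau=\tau^{-Q}k\circ\delta_{1/\tau}$, and mollify functions $V$ on $H$ by
$$V_\tau(y)=\int V(gy)k_\tau(g)\,dg=\int V(y')k_\tau(y'y^{-1})\,dy'.$$
This operation commutes with the left-invariant fields $X_i$. Its kernel has $C^1$ norm at most $C\tau^{-Q-s}$. Hence, pointwise on $B_{1/2}$,
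$$|XU_\tau-\bar\xi_\tau|+|X^*a_\tau|+|X^*(Ua)_\tau+e_\tau|\le C\tau .\tag{4.5}$$

**Step 3: monotonicity.** Fix $\phi\in C_c^\infty(B_{1/2};[0,1])$ equal to $1$ on $B_{1/4}$. Test the third term of (4.5) with $\phi$ and the second with $U_\tau\phi$. Use the first to replace $XU_\tau$ by $\bar\xi_\tau$. Subtracting the results gives
$$\int(e_\tau-a_\tau\cdot\bar\xi_\tau)\phi=-\int\big((Ua)_\tau-U_\tau a_\tau\big)\cdot X\phi+O(\tau).$$
The right side is $O(h)$, by (4.3), Hölder's inequality and the identity
$$\big((Ua)_\tau-U_\tau a_\tau\big)(y)=\int\big(U(gy)-U_\tau(y)\big)a(gy)\,k_\tau(g)\,dg .$$

For fixed $y$, the vector $\bar\xi_\tau(y)$ is the mean of $\xi(gy,z)$ under the probability measure $d\mathbb P=k_\tau(g)\psi(z)\,dg\,dz$. Therefore
$$(e_\tau-a_\tau\cdot\bar\xi_\tau)(y)=\int\big(A(\xi(gy,z))-A(\bar\xi_\tau(y))\big)\cdot\big(\xi(gy,z)-\bar\xi_\tau(y)\big)\,d\mathbb P\ \ge0 .$$
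By the first inequality of (2.2), together with (4.5),
$$\int_{B_{1/4}}\int|\xi(gy,z)-XU_\tau(y)|^p\,d\mathbb P\,dy\quad\text{is small}.\tag{4.6}$$
By the second inequality of (2.2) and Jensen's inequality, $\|a_\tau-A(XU_\tau)\|_{L^{p'}(B_{1/4})}$ is small as well.

**Step 4: comparison with an exact solution.** Let $W_0$ be the completion of $C_c^\infty(B_{1/4})$ in the norm $\|X\varphi\|_p$. By Step 3, (4.5) and the Poincaré inequality,
$$\Big|\int A(XU_\tau)\cdot X\varphi\Big|\le C\varepsilon^\theta\|X\varphi\|_p\qquad(\varphi\in W_0).\tag{4.7}$$
The Browder–Minty theorem gives $v\in U_\tau+W_0$ with $X^*A(Xv)=0$ in $B_{1/4}$. Testing with $v-U_\tau$ shows that $\|Xv\|_p\le C$.

Take $\varphi=U_\tau-v$ in (4.7) and use (2.2). It follows that $XU_\tau-Xv$, and hence $U_\tau-v$, is small in $L^p(B_{1/4})$. Since Theorem 1 holds in $H$, a dilation gives
$$\|Xv\|_{C^\alpha(B_{1/8})}\le C .$$

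In (4.6), restrict $y$ to $B_{1/10}$. Replace $XU_\tau(y)$ first by $Xv(y)$ and then by $Xv(gy)$; the last two differ by at most $C\tau^\alpha$. Substitute $y'=gy$, and note that $gB_{1/10}\supset B_{1/16}$. We conclude that $\|\xi-Xv\|_{p,1/16}$ is small. By (4.3) and the hypothesis on $u-U$, the norm $\|u-v\|_{p,1/16}$ is also small.

Take $c=v(0)$ and $b=Xv(0)$. For $\rho\le1/16$ we have $|v-c|\le C\rho$ and $|Xv-b|\le C\rho^\alpha$ on $B_\rho$, and (4.2) follows. For $\rho>1/16$, (4.2) is trivial because $|b|+|c|\le C$. ∎

Let $D_r(y,z)=(\delta_ry,r^\omega z)$. Define the rescaled fields $Y^r$ on $\mathcal C_1$ by $Y_i^r(\phi\circ D_r)=r\,(Y_i\phi)\circ D_r$. Let $U^r(y)$ denote the mean of $u(y,\cdot)$ over $(-r^\omega,r^\omega)$.

**Proposition 8.** *Assume either $\lambda=0$, or $\lambda=1$ and $\omega=2$. Suppose that (4.1) holds in $\mathcal C_{r_0}$, where $r_0\le1$, and that $\|u\|_{p,r_0}+\|\xi\|_{p,r_0}\le\Lambda$. Suppose that for some $A\in\mathcal A$, some $\gamma>0$, and all $r\le r_0$:*

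*(a) $\|Y^r-X\|_{C^1(\mathcal C_1)}\le\Lambda r^\gamma$;*

*(b) $\|\sigma-A(\xi)\|_{p',r}+r\|f\|_{p',r}\le\Lambda r^\gamma(1+\|\xi\|_{p,r})^{p-1}$;*

*(c) $\|u-U^r\|_{\max(p,p'),r}\le\Lambda r^{1+\gamma}$.*

*Then there is $b\in\mathbb R^m$ such that*
$$|b|\le C,\qquad \|\xi-b\|_{p,r}\le Cr^{\alpha'}\quad(r\le r_0).$$
*Here $\alpha'\in(0,1)$ depends only on $H,p,L,\omega,\gamma$, and $C$ depends also on $\Lambda$ and $r_0$.*

*Proof.* Put
$$M(r)=1+\|\xi\|_{p,r}+r^{-1}\min_c\|u-c\|_{p,r},$$
and let $c_r$ attain the minimum. Clearly
$$M(r')\le(r/r')^{\nu+1}M(r)\qquad(r'\le r).\tag{4.8}$$

Fix $r$, write $M=M(r)$, and set
$$\hat u=\frac{u\circ D_r-c_r}{rM},\quad \hat\sigma=\frac{\sigma\circ D_r}{M^{p-1}},\quad \hat f=\frac{r\,f\circ D_r}{M^{p-1}},\quad \hat\lambda=\lambda M^{2-p},\quad \hat A=\frac{A(M\,\cdot)}{M^{p-1}}.$$
These satisfy (4.1) in $\mathcal C_1$ for the fields $Y^r$, and $Y^r\hat u=\xi\circ D_r/M$. If $\hat U$ is the mean of $\hat u$ in $z$, then (c) and $M\ge1$ give
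$$\hat\lambda\|\hat u-\hat U\|_{p',1}\le M^{1-p}\Lambda r^\gamma\le\Lambda r^\gamma .$$
So Lemma 7 applies with $\varepsilon=4\Lambda r^\gamma$. Scaling back, we obtain for $0<\rho\le1$
$$M(\rho r)\le C_1\big(1+r^{\gamma\theta}\rho^{-\nu-1}\big)M(r),\tag{4.9}$$
$$\min_b\|\xi-b\|_{p,\rho r}\le C_1\big(\rho^\alpha+r^{\gamma\theta}\rho^{-\nu}\big)M(r).\tag{4.10}$$

Let $\kappa=\gamma\theta/(\alpha+\nu)$. Fix $\rho<1$ with $2C_1\le\rho^{-\alpha\kappa/2}$. For all $r$ with $r^{\gamma\theta}\le\rho^{\nu+1}$, (4.9) gives $M(\rho r)\le\rho^{-\alpha\kappa/2}M(r)$. Iterating and using (4.8), we get
$$M(r)\le Cr^{-\alpha\kappa/2}\qquad(r\le r_0).$$

Now take $\rho=r^\kappa$ in (4.10). The right side is then at most $Cr^{\alpha\kappa/2}$. Hence
$$\min_b\|\xi-b\|_{p,r}\le Cr^{\alpha'},\qquad \alpha'=\frac{\alpha\kappa}{2(1+\kappa)}.$$
This holds for $r\le r_0^{1+\kappa}$, and so, with a larger $C$, for all $r\le r_0$. The minimizers at radii $r$ and $r/2$ differ by at most $Cr^{\alpha'}$. Their limit along the radii $2^{-j}r_0$ is the required vector $b$. ∎

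We will verify (c) as follows. Suppose that
$$\|u(\cdot,\cdot+h)-u\|_{L^q(\mathcal C_{r_0})}\le C|h|^\beta\qquad(|h|\le2r_0^\omega).$$
Then Jensen's inequality gives
$$\|u-U^r\|_{q,r}\le Cr^{\omega\beta-\nu/q}.\tag{4.11}$$
So (c) holds for some $\gamma>0$ if $\omega\beta>1$ and $q$ is large enough.

The next lemma turns the pointwise conclusion of Proposition 8 into Hölder continuity.

**Lemma 9.** *Let $\Theta_x(x')\in H\times\mathbb R$ be smooth for $x,x'$ near $x_0\in\mathbb R^{n+1}$. Assume that each $\Theta_x$ is a diffeomorphism onto its image, with $\Theta_x(x)=0$. Let $\xi$ be integrable near $x_0$. Suppose that for all $x$ near $x_0$ there is a vector $b(x)$ with*
$$|b(x)|\le K,\qquad \|\xi\circ\Theta_x^{-1}-b(x)\|_{1,r}\le Kr^{\alpha'}\quad(r\le r_0).$$
*Put $\bar s=\max\{s,\omega\}$. Then, on a smaller neighbourhood of $x_0$, we have $\xi=b$ almost everywhere and $\|b\|_{C^{\alpha'/\bar s}}\le CK$. Neither this neighbourhood nor $C$ depends on $\xi$.*

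*Proof.* The sets $E(x,r)=\Theta_x^{-1}(\mathcal C_r)$ have measure comparable to $r^\nu$ and diameter at most $Cr$. We have $|\Theta_x-\Theta_{x'}|\le C|x-x'|$. The Euclidean distance from $\mathcal C_{r/2}$ to the complement of $\mathcal C_r$ is at least $cr^{\bar s}$.

Hence $E(x,r/2)\subset E(x',r)$ whenever $|x-x'|\le c'r^{\bar s}$. Averaging over $E(x,r/2)$ then gives $|b(x)-b(x')|\le CKr^{\alpha'}$. This is the Hölder bound.

It follows that $\int_{E(x,r)}|\xi-b|\le CKr^{\nu+\alpha'/\bar s}$. Differentiating $\Theta_x(x)=0$ shows that $x\mapsto\Theta_x(x')$ is also a local diffeomorphism at $x=x'$. So the set $\{x:x'\in E(x,r)\}$ has measure at least $cr^\nu$. Integrate the last inequality in $x$, use Fubini's theorem, divide by $r^\nu$, and let $r\to0$. We obtain $\xi=b$ almost everywhere near $x_0$. ∎

## 5. Proof of Theorem 1

We use induction on $\dim G$, with the number $m$ of generators fixed. If $\dim G=m$, then $G=\mathbb R^m$ and (F2) applies.

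Otherwise $G$ has step $s\ge2$. Choose a graded basis of its Lie algebra whose last element $Z$ lies in the last layer. The quotient $H=G/\exp(\mathbb RZ)$ is a Carnot group with $m$ generators and smaller dimension. By induction, Theorem 1 holds for $H$.

Exponential coordinates identify $G$ with $H\times\mathbb R$, and $(y,z)\exp(hZ)=(y,z+h)$. Write $Y$ for the horizontal frame of $G$ and $X$ for that of $H$. Then
$$Y_i=X_i+P_i(y)\,\partial_z,$$
where $P_i$ is a polynomial with $P_i(\delta_ry)=r^{s-1}P_i(y)$. Consequently
$$Y_i^r=X_i+r^{s-\omega}P_i(y)\,\partial_z .\tag{5.1}$$

Choose the parameters in the following order:

1. $\beta>1/s$ satisfying (3.5);
2. $\omega$ with $1/\beta<\omega<s$, so that $\omega>1$;
3. $q\ge\max\{p,p'\}$ with $\omega\beta-\nu/q>1$.

Put
$$\gamma=\min\{s-\omega,\ \omega\beta-\nu/q-1\}>0 .$$

By (F1), left translation, dilation, division by a constant and a covering argument, it suffices to treat solutions in $B_1^G$ with $|u|\le1$, and to bound $Yu$ in a Hölder norm on a fixed neighbourhood of $0$. For such solutions, (F1) also gives $\|Yu\|_{L^p(B^G_{1/2})}\le C$.

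Fix $r_0$ so small that $\mathcal C_{r_0}\subset B^G_{1/4}$ and $2r_0^\omega\le h_0$, with $h_0$ from Proposition 5. For $x\in B_{1/4}^G$, the function $u_x=u(x\,\cdot)$ satisfies (4.1) in $\mathcal C_{r_0}$, with $\lambda=0$, $f=0$ and $\sigma=A(Yu_x)$.

The hypotheses of Proposition 8 hold uniformly in $x$, $u$ and $A$. Indeed, (a) follows from (5.1), (b) is trivial, and (c) follows from Proposition 5 and (4.11).

Proposition 8 and Lemma 9, with $\Theta_x(x')=x^{-1}x'$, now give the required Hölder bound for $Yu$. Its exponent and constant depend only on $G,p,L$. ∎

## 6. Proof of Theorems 2 and 3

We prove the two theorems together. Let $H$ be the free group in (F3), so that $Q=Q_{m,s}$. By Theorem 1, Section 4 applies to $H$. Take $\omega=2$.

For Theorem 2, let $\lambda=0$ and regard $u$ as independent of an extra variable $t$. For Theorem 3, let $\lambda=1$ and $f=0$.

Regard $u$, $A$ and $f$ as independent of the variables added in (F3). Then $\widetilde Xu=Xu$, so it suffices to prove that $\widetilde Xu$ is Hölder continuous. For $(x,t)$ in a small compact subset of the lifted domain, use the chart
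$$(x',t')\longmapsto(y,z)=(\Theta_x(x'),\,t'-t).\tag{6.1}$$
Let $Y_i=(\Theta_x)_*\widetilde X_i$. In these coordinates, put $\xi=Yu$ and $\sigma=A(\Theta_x^{-1}(y),\xi)$. All constants below, and the small radius $r_0$, are uniform in $(x,t)$.

For any smooth vector fields $V_i$ we have $V^*\sigma=-\sum_i\big(V_i\sigma_i+(\operatorname{div}V_i)\sigma_i\big)$. Lifting and changing coordinates affect only the divergence terms. Hence, in $\mathcal C_{r_0}$,
$$\lambda\partial_zu+Y^*\sigma=\tilde f,\qquad |\tilde f|\le|f\circ\Theta_x^{-1}|+C(1+|\xi|)^{p-1}.$$
In particular $\tilde f\in L^{p'}$. The $Y_i$ are independent of $z$ and have no $\partial_z$ component, so both identities in (4.1) hold. We check the hypotheses of Proposition 8, with the frozen field $A(x,\cdot)\in\mathcal A$.

*(a)* Let $d_j$ be the weight of $y_j$. Then
$$Y_i^r-X^H_i=r\sum_jr^{-d_j}a_{ij}(x,\delta_ry)\,\partial_{y_j}.$$
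By (F3) and Taylor's theorem, the functions $r^{-d_j}a_{ij}(x,\delta_r\,\cdot)$ are bounded in $C^1(B_1)$. So $\|Y^r-X^H\|_{C^1(\mathcal C_1)}\le Cr$.

*(b)* On $B_r$ we have $|\Theta_x^{-1}(y)-x|\le Cr$. By (1.2),
$$\|\sigma-A(x,\xi)\|_{p',r}\le Cr^{\gamma_0}(1+\|\xi\|_{p,r})^{p-1}.$$
By Hölder's inequality, since $f$ does not depend on $z$,
$$r\|\tilde f\|_{p',r}\le Cr^{1-Q/q_0}+Cr(1+\|\xi\|_{p,r})^{p-1}.$$
The first term on the right is absent in Theorem 3.

*(c)* In Theorem 2 we have $u=U^r$, so there is nothing to prove. In Theorem 3, the estimate of Proposition 6 passes to the lifted function and to the chart (6.1). By (4.11),
$$\|u-U^r\|_{q,r}\le Cr^{\frac2{1+d}-\frac\nu q}.$$
Since $d<1$, the exponent exceeds $1$ for large $q$.

Thus (a)–(c) hold with some $\gamma>0$ depending only on $m,s,p,\gamma_0$ and, in Theorem 2, on $q_0$. Proposition 8 and Lemma 9, applied with the charts (6.1), show that $\widetilde Xu$ is locally Hölder continuous in $(x,t)$. The exponent has the stated dependence.

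The assertion about $\partial_tu$ for $p\ge2$ is contained in Proposition 6. ∎
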